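\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\EE{\mathbb{E}}
\newcommand\e{\varepsilon}
\newcommand\cc{\mathfrak{c}}
\newcommand\cR{\mathcal{R}}
\newcommand\cM{\mathcal{M}}
\newcommand\cE{\mathcal{E}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\cV{\mathcal{V}}
\newcommand\TT{\mathsf{T}}
\newcommand\dd{\,{\rm d}}
\DeclareMathOperator{\cp}{Cap}
\DeclareMathOperator{\diam}{diam}

\title{Limiting Shape for the Large Scale Asymptotics of an Autocatalytic Reaction between Subdiffusive Particles}
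\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Subdiffusive particles jump less and less often as time passes, so a reaction front that they carry should slow down. We consider the reaction on contact $A+B\to2A$ in a Poisson system of continuous time random walks on $\ZZ^d$ whose waiting times have tail $a^{-\mu}$, with $0<\mu<1$. We prove, in every dimension, that the invaded region is almost surely asymptotic to a Euclidean ball of radius proportional to $t^\chi$, where
\[
\chi=1-\frac{(1-\mu)(2-\mu)}{2+(\min(d,4)-2)\mu},
\]
with a logarithmic correction when $d=4$. For $d=1$ this is the law $t^\mu$ predicted by Froemberg, Schmidt-Martens, Sokolov and Sagu\'es. For $d\geq4$ the front is pulled and we compute the prefactor. For $d\leq3$ the prefactor is given by a continuum growth model. The main obstacles are the long memory of the particles and the absence of an exactly subadditive passage time.
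\end{abstract}

\section{Introduction}

\subsection{Model description}

In a crowded medium such as the interior of a cell, a molecule may stay trapped for very long periods, and its mean squared displacement then grows like $t^\mu$ with $0<\mu<1$. The usual model is a continuous time random walk \cite{MW} whose waiting times have infinite mean. Its law solves an age-structured jump-renewal equation. Calvez, Gabriel and Mateos Gonz\'alez \cite{CGM} derived the Hamilton-Jacobi equation that governs the exponential tails of the solution, as a first step towards reaction-subdiffusion fronts. Fractional limits of such equations, still without reaction, are obtained in \cite{BGLQ,PT}.

The present article locates the front for the basic autocatalytic reaction $A+B\to2A$. Formal predictions for such fronts depend strongly on how the reaction is inserted into the equation \cite{Fedotov,FSSS08}, and the continuous description is expected to fail at large times \cite{FSSS11}. We therefore work with the particles themselves.

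\begin{hyp}[Jump rate $\beta$]\label{hyp_beta}
The function $\beta:[0,\infty)\to(0,\infty)$ is non-increasing, and for some $\mu\in(0,1)$,
\[
\Psi(a):=\exp\Big(-\int_0^a\beta\Big)\sim a^{-\mu}\qquad\text{as }a\to\infty .
\]
\end{hyp}

The rate $\beta(a)=\mu/(1+a)$ of \cite{CGM} is an example. A \emph{walker} consists of a simple random walk $(S_j)_{j\geq0}$ on $\ZZ^d$ and an independent clock $0=T_0<T_1<\cdots$, whose increments are independent with density $\Phi=\beta\Psi$. It sits at $S_j$ during $[T_j,T_{j+1})$.

\begin{hyp}[Initial condition]\label{hyp_IC}
At time $0$ the sites of $\ZZ^d$ carry independent Poisson numbers of particles, of mean $\rho>0$. The particles move as independent walkers. A finite, non-empty set of them is initially of type $A$.
\end{hyp}

We say that particles of type $A$ are \emph{infected}. A particle becomes infected, for ever, as soon as it shares a site with an infected particle. This has no effect on its clock. More precisely, an \emph{infection path} consists of particles $i_0,\dots,i_m$ and times $\tau_0\leq\dots\leq\tau_{m+1}$ such that $i_{k-1}$ and $i_k$ are at the same site at time $\tau_k$, for $1\le k\le m$. The path follows $i_k$ during $[\tau_k,\tau_{k+1}]$. A particle is infected at time $t$ if such a path leads to it, by that time, from an initially infected particle. We denote by $\cV(t)$ the set of sites visited by an infected particle up to time $t$.

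With exponential waiting times this is the model of Kesten and Sidoravicius, who proved that $\cV(t)$ grows linearly \cite{KS05} and has an asymptotic shape \cite{KS08}, which they did not identify. See \cite{BR} for fluctuations in dimension one, \cite{DS} for unequal jump rates, and \cite{AHS} for a related model with heavy-tailed jump lengths. Under Hypothesis~\ref{hyp_beta} and for $d=1$, Froemberg, Schmidt-Martens, Sokolov and Sagu\'es \cite{SFSS09,FSSS11} predicted, from simulations and a crossover argument, a front position proportional to $\rho t^\mu$. We know of no proof of this law, and of no prediction for this particle system when $d\geq2$.

\subsection{Natural scales and formal derivation of the speed}\label{ss_scales}

The mean number of jumps per site and per unit time is
\begin{equation}\label{eq_h}
h(t)=\rho\sum_{j\geq1}\Phi^{*j}(t)\sim\frac{\rho\sin\pi\mu}{\pi}\,t^{\mu-1}.
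\end{equation}
At a large time $t$, almost all particles are in the middle of a very long wait. A moving infected particle thus leaves behind it a trail of infected sleeping particles. In a time $s$ it makes about $\ell^2=s^\mu$ steps. Other moving particles reach this trail at a rate of order $h(t)\cc(\ell)$, where $\cc(\ell)$ plays the role of the capacity of the trail:
\begin{equation}\label{eq_cc}
\cc(\ell)=\ell^{d-2}\quad(d\leq3),\qquad
\cc(\ell)=\frac{\pi^2}{8}\frac{\ell^2}{\ln\ell^2}\quad(d=4),\qquad
\cc(\ell)=\gamma_d(1-e^{-\rho})\,\ell^2\quad(d\geq5).
\end{equation}
Here $\gamma_d(q)$ is the capacity per step of the range of a simple random walk whose sites are kept independently with probability $q$; see Proposition~\ref{prop_cap}. For large $t$ we define the length $\ell=\ell(t)\to\infty$ and the duration $s=s(t)$ by
\begin{equation}\label{eq_scales}
\ell^2=s^\mu,\qquad h(t)\,s\,\cc(\ell)=1 .
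\end{equation}
The front should move at speed $v\ell/s$, for a constant $v=v(d,\mu)$ that we now define.

\paragraph{Dimensions $d\geq4$.}
Two given trails seldom meet, so the infection should advance like a branching process. Let $\hat\Phi$ be the Laplace transform of $\Phi$ and $\hat\omega(p)=\EE e^{p\cdot(S_1-S_0)}$. Looking for exponential profiles gives
\[
\lambda\big(1-\hat\Phi(\lambda)\hat\omega(p)\big)=h(t)\cc(\ell)\ell^{-2}.
\]
With a zero right-hand side, this is the relation that defines the Hamiltonian $\lambda=H(p)$ in \cite{CGM}. In the units $\ell$ and $s$ it becomes $\lambda G(\lambda,p)=1$, where
\[
G(\lambda,p)=\Gamma(1-\mu)\lambda^\mu-\frac{|p|^2}{2d}.
\]
We take for $v$ the speed of the corresponding pulled front:
\begin{equation}\label{eq_v_high}
v=\min_{\lambda G(\lambda,p)=1}\frac{\lambda}{|p|}
=\Big(\frac{2-\mu}{2d(1+\mu)}\Big)^{\frac12}\Big(\frac{3}{(2-\mu)\Gamma(1-\mu)}\Big)^{\frac{3}{2+2\mu}} .
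\end{equation}

\paragraph{Dimensions $d\leq3$.}
A box of size $\ell$ now contains only a bounded number of particles that move during a time $s$, and the limit is random. Consider a Poisson process of triples $(\sigma,Y,\Theta)$, where:
\begin{itemize}
\item $(\sigma,Y(0))$ has intensity $\sigma^{-\mu}\dd\sigma\dd y$ on $(0,\infty)\times\RR^d$;
\item $Y$ is a Brownian motion with covariance matrix $d^{-1}{\rm Id}$;
\item $\Theta-\sigma$ is an independent subordinator with Laplace exponent $\Gamma(1-\mu)\lambda^\mu$.
\end{itemize}
Such a point represents a particle that wakes up at time $\sigma$ and is at $Y(u)$ at time $\Theta(u)$. A \emph{continuum relay in $[0,K]$} is a concatenation of arcs $Y_i[u_i,u_i']$, $1\leq i\leq m$, of distinct points, with $u_i<u_i'$ and
\begin{equation}\label{eq_relay}
Y_i(u_i')=Y_{i+1}(u_{i+1}),\qquad \Theta_i(u_i'-)\leq\Theta_{i+1}(u_{i+1}),\qquad\Theta_m(u_m'-)\leq K .
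\end{equation}
Let $F(K,y)$ be the event that some continuum relay in $[0,K]$ starts in the closed Euclidean ball $B(0,K)$ and has endpoints at distance at least $y$. We set
\begin{equation}\label{eq_v_low}
v=\inf\Big\{w>0:\ \liminf_{K\to\infty}\PP\big(F(K,wK)\big)=0\Big\}.
\end{equation}

\subsection{Main results}

Let
\[
\theta=\frac{2-\mu}{2+(\min(d,4)-2)\mu},\qquad\chi=1-(1-\mu)\theta,\qquad
R(t)=\frac v\chi\Big(\frac{\rho\sin\pi\mu}{\pi}\,\Lambda(t)\Big)^{\theta}t^\chi,
\]
where
\[
\Lambda(t)=1\quad(d\leq3),\qquad
\Lambda(t)=\frac{\pi^2(1+\mu)}{8\mu(1-\mu)\ln t}\quad(d=4),\qquad
\Lambda(t)=\gamma_d(1-e^{-\rho})\quad(d\geq5).
\]
By \eqref{eq_h}--\eqref{eq_scales}, $R$ is equivalent at infinity to a primitive of $v\ell/s$.

\begin{thm}[Shape theorem]\label{thm_main}
Let $d\geq1$ and assume Hypotheses~\ref{hyp_beta} and~\ref{hyp_IC}. Then $0<v<\infty$. Almost surely, for every $\e\in(0,1)$ and all sufficiently large $t$,
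\[
B\big(0,(1-\e)R(t)\big)\cap\ZZ^d\ \subset\ \cV(t)\ \subset\ B\big(0,(1+\e)R(t)\big),
\]
and every particle located in the smaller ball at time $t$ is infected.
\end{thm}

\begin{cor}\label{cor_number}
Almost surely, the number of infected particles at time $t$ is equivalent to $\rho$ times the volume of $B(0,R(t))$.
\end{cor}

\begin{rem}[About the exponents]
In dimensions $1$, $2$, $3$ and $d\geq4$, the exponent $\chi$ equals respectively
\[
\mu,\qquad\frac{\mu(3-\mu)}2,\qquad\frac{\mu(4-\mu)}{2+\mu},\qquad\frac{\mu(5-\mu)}{2+2\mu}.
\]
Thus $\mu\leq\chi<1$. The speed of the front tends to zero, yet the front is much faster than a single particle, which travels a distance of order $t^{\mu/2}$. For $d=1$ we get $R(t)=v\rho\,\frac{\sin\pi\mu}{\pi\mu}\,t^\mu$. This is formula (31) of \cite{FSSS11}, with $v$ in place of their heuristic value $1/2$, which their simulations found too small.
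\end{rem}

\subsection{Organization of the article}

Section~\ref{sec_walkers} gathers estimates on walkers and their trails. Sections~\ref{sec_upper} and~\ref{sec_lower} bound the speed from above and from below over a time window in which $h$ is almost constant. Theorem~\ref{thm_main} is deduced in Subsection~\ref{ss_conclusion}. The Appendix discusses the method and its sources.

\section{Properties of the walkers and of their trails}\label{sec_walkers}

Throughout, $t$ is large and $h,\ell,s,\cc$ stand for their values at $t$. We set
\[
\varpi=\cc\,\ell^{2-d}\leq C,\qquad\eta=\mu^2/30,\qquad W=t^{1-\eta}.
\]
The interval $[t,t+W]$ is \emph{the window}, and a \emph{sleeper} is a particle that does not jump during it. Note that $\varpi=1$ for $d\le3$. From \eqref{eq_scales},
\begin{equation}\label{eq_sizes}
hs^{1-\mu}\ell^d=\varpi^{-1},\qquad \ell\leq Ct^{\mu(1-\mu)/(2-\mu)},\qquad s\leq Ct^{1-15\eta}.
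\end{equation}
The constants $c,C>0$ may depend on the parameters already fixed, but never on $t$ or on the scale $r$ of Section~\ref{sec_lower}. Integer parts are omitted. An event has \emph{overwhelming probability} if it fails with probability $O(t^{-k})$ for every $k$.

The trajectories form a Poisson process, and we use two general facts about it. The \emph{Mecke formula} \cite[Chapter~4]{LP} says that the expectation of a sum over $m$ distinct points is computed by integrating these points against the intensity and adding them to an independent copy of the process. The \emph{BK inequality} \cite{vdB} says that the probability that several increasing events are witnessed by disjoint sets of points is at most the product of their probabilities. Standard estimates on the simple random walk and its transition kernel $p_j$ are taken from \cite{LL}.

\begin{prop}[Jumps]\label{prop_jumps}~
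\begin{enumerate}
\item[(i)] The function $h$ is non-increasing, is bounded by $\rho\beta(0)$, and satisfies \eqref{eq_h}.
\item[(ii)] Jumps into a given site have intensity $h(\tau)\dd\tau$. Given such a jump, the future of the particle is a fresh walker. Its earlier positions, read backwards, form a simple random walk independent of the clock and of the future. The $j$ preceding times between jumps have the sub-probability density $\Phi(a_1)\cdots\Phi(a_j)\,h(\tau-\sum a_i)/h(\tau)$ on $\{\sum a_i<\tau\}$.
\item[(iii)] The particles whose first jump after time $t_1$ occurs at $t_1+\sigma$ and leads to a given site have intensity $(1+o(1))h\Psi(\sigma)\dd\sigma$, uniformly for $t_1\in[t,t+3W]$ and $\sigma\leq3W$. In particular, the sleepers have density $\rho-o(1)$.
\item[(iv)] For $0<\lambda\leq1$, a walker moves to a distance $y$ within time $a$ with probability at most $C\exp(\lambda a-c\lambda^{\mu/2}y)$. The same bound holds for the motion of a particle during $[t_2-a,t_2]\subset[t,t+3W]$, given its trajectory from its last jump before $t_2$ onwards.
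\item[(v)] Let $\e>0$, $1\leq a\leq2W/s$ and $y\geq\e a$. Fix a ball of radius $a\ell/\e$ and a time interval of length $as$ that starts in the window. The mean number of particles whose trajectory during this interval meets the ball and has diameter at least $y\ell$ is at most $C_\e\varpi^{-1}e^{-c_\e y}$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) A non-increasing failure rate gives a concave renewal function \cite{Brown}. Since $1-\hat\Phi(\lambda)=\lambda\hat\Psi(\lambda)\sim\Gamma(1-\mu)\lambda^\mu$ at $0$, the Tauberian theorem for monotone densities gives \eqref{eq_h}.

(ii) The counting measure is reversible for the walk, and the clock is independent of the walk. It remains to sum over the index of the jump.

(iii) The intensity is $\rho\Phi(t_1+\sigma)+\int_0^{t_1}h(t_1-a)\Phi(a+\sigma)\dd a$. The ages $a\leq\e t$ contribute $(1+O(\e)+o(1))h\Psi(\sigma)$. As $\Phi$ is non-increasing, $\Phi(a)\leq Ca^{-1-\mu}$. The other terms are therefore $O_\e(1/t)=o(h\Psi(3W))$. The density of particles that jump during the window is $O(hW^{1-\mu})=o(1)$.

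(iv) If $|p|=c\lambda^{\mu/2}$, then $\hat\omega(p)\hat\Phi(\lambda)\leq1$, so $e^{p\cdot S_j-\lambda T_j}$ is a supermartingale. Apply the maximal inequality in each coordinate direction. For the second claim, (ii) shows that the probability of at least $j$ further jumps in the interval, before the last one, is at most $2\PP(T_j\leq a)$.

(v) By (iii) and \eqref{eq_sizes}, the first jumps in the interval have intensity at most $Ca\varpi^{-1}\ell^{-d}$ per site. By (iv), with $\lambda$ a small multiple of $1/s$, a subsequent displacement $y'\ell$ with $y'\geq y/3$ has probability at most $Ce^{-c_\e y'}$. Now sum over the sites.
\end{proof}

For a measure $\nu$ on $\ZZ^d$ of mass $|\nu|$, define the energy
\[
\cE_\varrho(\nu)=\sum_{j\leq\varrho^2}\sum_{x,y}p_j(x,y)\nu(x)\nu(y).
\]

\begin{prop}[Hitting a trail]\label{prop_hit}
Let $\varrho$ be large and let $\nu$ be carried by $A\subset B(z,3\varrho)$. A simple random walk started in $B(z,3\varrho)$ hits $A$ within $\varrho^2$ steps, and before leaving $B(z,4\varrho)$, with probability at least $c\varrho^{2-d}|\nu|^2/\cE_\varrho(\nu)$. The occupation measure $\nu$ of at most $\varrho^2$ steps of a walk satisfies $\EE\,\cE_\varrho(\nu)\leq C\varrho^4/\cc(\varrho)$.
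\end{prop}

\begin{proof}
Let $Z$ be the sum of $\nu(S_j)$ over the indices $j\in[\varrho^2/2,\varrho^2]$ that precede the exit. The local limit theorem for the killed walk gives $\EE Z\geq c\varrho^{2-d}|\nu|$. The Markov property gives $\EE Z^2\leq C\varrho^{2-d}\cE_\varrho(\nu)$. We conclude with $\PP(Z>0)\geq(\EE Z)^2/\EE Z^2$. The mean energy of the occupation measure is at most $C\varrho^2\sum_{k\leq2\varrho^2}(k+1)^{1-d/2}$, which gives the last claim.
\end{proof}

In low dimensions, a walk that comes close to a trail hits it many times. The next statement is a variant of an estimate of Lawler \cite{Lawler}. We write $S[i,j]=\{S_i,\dots,S_j\}$.

\begin{prop}[Trails for $d\leq3$]\label{prop_uniform}
Let $d\leq3$ and $U,\e,k>0$. There is $\xi>0$ such that, for large $\ell$, a simple random walk $S$ has the following property with probability at least $1-\e$. For all $j\in[\e\ell^2,U\ell^2]$ and $x\in B(S_j,\xi\ell)$, an independent walk from $x$ visits at least $k$ distinct sites of $S[j-\e\ell^2,j]$ within $\e\ell^2$ steps, with probability at least $1-\e$.
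\end{prop}

\begin{proof}
By time reversal we may consider $S[j,j+\e\ell^2]$ instead. Let $N$ be large and $\varrho_i=4^{-i}\ell$. Fix an index $j'$, put $z=S_{j'}$, and follow $S$ after $j'$. Call $i\in(N,2N]$ \emph{good} if the $\vartheta\varrho_i^2$ steps that follow the first exit from $B(z,2\varrho_i)$ stay within $\varrho_i/2$ of the exit point, and their occupation measure has energy $\cE_{\varrho_i}\leq\vartheta^{-1}\varrho_i^{6-d}$. These events are decided one after the other. By Proposition~\ref{prop_hit}, each has conditional probability as close to $1$ as we wish when $\vartheta$ is small. Fix $\vartheta$, independently of $N$, so that at least $N/2$ scales are good outside an event of probability $4^{-6N}$.

Let $j'$ run over a grid of mesh $4^{-5N}\ell^2$. With probability tending to $1$ as $N\to\infty$, three things hold for every grid index:
\begin{itemize}
\item at least $N/2$ scales are good;
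\item $S$ has moved by less than $\varrho_{2N}/2$ since the previous grid index;
\item $S$ leaves $B(z,\varrho_N)$ within $\e\ell^2/2$ steps.
\end{itemize}
Put $\xi\ell=\varrho_{2N}/2$. Given $j$ and $x$, let $j'$ be the next grid index, so that $x\in B(z,\varrho_{2N})$. For each good $i$, the second walk hits the corresponding part of $S$ between its exits from $B(z,\varrho_i)$ and $B(z,4\varrho_i)$ with conditional probability at least $c\vartheta^3$, by Proposition~\ref{prop_hit}. These parts lie in disjoint shells. Moreover, the second walk leaves $B(z,\varrho_N)$ within $\e\ell^2$ steps with probability tending to $1$. It suffices to take $N$ large.
\end{proof}

Let now $d\geq4$ and $g=\sum_jp_j$. For a finite set $A$ and $x\in A$, let $e_A(x)$ be the probability that a walk from $x$ never returns to $A$. The capacity $\cp(A)=\sum_xe_A(x)$ is increasing and subadditive, and
\begin{equation}\label{eq_potential}
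\PP_x(S\text{ hits }A)=\sum_yg(x,y)e_A(y),\qquad
\cp(A)=\sup_\nu\big(2|\nu|-\cE_\infty(\nu)\big)=\sup_\nu\frac{|\nu|^2}{\cE_\infty(\nu)},
\end{equation}
where $\nu$ runs over the measures on $A$. We denote by $A^q$ the set obtained by keeping each site of $A$ independently with probability $q$. We also put
\[
\cM_q(A,A')=\sum_{z\in\ZZ^d}\Big(1-(1-q)^{|A\cap(A'+z)|}\Big).
\]
This is the mean number of translates of $A'$ that meet $A^q$; it makes sense in any dimension.

\begin{prop}[Trails for $d\geq4$]\label{prop_cap}
Let $q\in(0,1]$, and let $\cR,\cR'$ be the ranges of two independent walks of $n$ steps. For $d=4$, put $c_q(n)=\frac{\pi^2}8\frac n{\ln n}$. For $d\geq5$, put $c_q(n)=\gamma_d(q)n$, for a suitable continuous positive function $\gamma_d$. Then
\[
\frac{\cp(\cR^q)}{c_q(n)}\to1\ \text{ in }L^1,\qquad\quad\|\cM_q(\cR,\cR')\|_{L^4}\leq(1+o(1))\,n\,c_q(n).
\]
\end{prop}

\begin{proof}
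Let $d\geq5$. The set function $A\mapsto\EE\cp(A^q)$ is subadditive, and Kingman's theorem applied along the walk defines $\gamma_d(q)$. Given the walk, the variance of $\cp(\cR^q)$ is at most $n+1$, by the Efron-Stein inequality. This gives the convergence. One site changes the capacity by at most $1$, so $\gamma_d$ is Lipschitz continuous. Since $e_{A^q}\geq e_A$ on $A^q$, we have $\gamma_d(q)\geq q\gamma_d(1)$, and $\gamma_d(1)>0$ by \cite{JO}.

Let $d=4$. By \cite{ASS}, $\cp(\cR)/c_1(n)$ tends to $1$ almost surely and its mean tends to $1$. As $\cR^q\subset\cR$, we only need a lower bound on $\EE\cp(\cR^q)$. Let $\nu$ be the occupation measure restricted to $\cR^q$. Since $\sum_{j\geq k}p_j(0,0)\sim4/(\pi^2k)$, we have $\EE|\nu|\sim qn$ and $\EE\cE_\infty(\nu)\sim8\pi^{-2}q^2n\ln n$. By \eqref{eq_potential} and Cauchy-Schwarz,
\[
\EE\cp(\cR^q)\geq(\EE|\nu|)^2/\EE\cE_\infty(\nu)\sim c_q(n).
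\]

We turn to $\cM_q$. Decomposing according to the last visit to a finite set $A$ gives
\[
\EE\cM_1(A,S[0,m])=\sum_{j=0}^m\sum_{x\in A}\PP_x\big(S[1,j]\cap A=\emptyset\big)\leq(m+1)\cp(A)+C|A|^2\ln m,
\]
because a visit to $A$ after step $j$ has probability at most $C|A|/(j+1)$. Cut the first walk into parts of $n/\ln^6n$ steps and the second into parts of $n/\ln^3n$ steps. Then $\cM_q(\cR,\cR')$ is at most the sum $\Sigma$ of $\cM_q$ over all pairs of parts. The last display yields
\[
\EE\Sigma\leq(1+o(1))nc_q(n)+Cn^2/\ln^2n.
\]
By translation invariance, $\Sigma$ is a function of the increments of the parts, which are independent. Changing a part of $m$ steps changes $\Sigma$ by at most $Cnm$. The bounded differences inequality gives $\|\Sigma-\EE\Sigma\|_{L^4}\leq Cn^2/\ln^{3/2}n$.
\end{proof}

\section{Upper bound on the speed}\label{sec_upper}

The purpose of this section is to prove the following result.

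\begin{thm}\label{thm_upper}
Let $w>v$. With overwhelming probability, every infection path that lies in the window and starts in $B(0,t^2)$ has endpoints at distance at most $wW\ell/s$.
\end{thm}

We may assume that the particles of an infection path are distinct, since a particle that appears twice can be followed in between. A particle that jumps while it is being followed is a \emph{carrier}, and these jumps form its \emph{ride}. The rides form a \emph{relay}: they are blocks of consecutive jumps of distinct particles, and each one begins at the site where the previous one ended, at a later time.

\subsection{Counting the relays}

\begin{lem}[Crude bound]\label{lem_crude}
The mean number of relays with $j$ jumps that start from a given site and lie in $[0,a]$ is at most $((1+\rho)\beta(0)a)^j/j!$.
\end{lem}

\begin{proof}
Use the Mecke formula. A jump made by a new carrier has intensity at most $\rho\beta(0)$ in time. A jump made by the current carrier has density at most $\beta(0)$.
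\end{proof}

\begin{lem}[Exponential bound]\label{lem_first}
Suppose either that $d\geq4$ and $\lambda G(\lambda,p)>1$, or that $d\leq3$, $|p|=1$ and $\lambda$ is a large enough constant. Let $Q$ be a cube of side $\ell$, let $t_1$ be in the window, and let $as\leq W$ and $y>0$. The probability that an infection path in $[t_1,t_1+as]$ starts in $Q$ and has a displacement $z$ with $p\cdot z\geq y\ell$ is at most
\[
C\varpi^{-1}e^{\lambda a-y}.
\]
For $d\leq3$ the bound holds for all relays.
\end{lem}

\begin{proof}
Let $n=\delta\ell^2$, where $\delta=1$ if $d\leq3$ and $\delta$ is small otherwise. Give each particle an independent uniform offset modulo $n$, and cut its jumps accordingly into \emph{pieces} of $n$ consecutive jumps. The range of the initial, incomplete piece is completed with fictitious earlier steps.

The $j$-th ride of a relay with $m$ carriers begins in an \emph{entry piece}, of range $\cR_j'$, and ends in an \emph{exit piece}, of range $\cR_j$. The exit piece comes $k_j\geq0$ pieces after the entry piece, so there are $(k_j-1)_+$ \emph{middle pieces}. We count the possible sequences of carriers and pieces.

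Put $\tau_0=t_1$. Let $\tau_j$ be the time of the first jump of the $j$-th entry piece after $\tau_{j-1}$, plus the waiting times that precede the jumps of the middle pieces. By induction, $\tau_j$ is well defined and is not later than the end of the $j$-th ride. It depends only on the clocks. If $z_j$ is the displacement along the middle pieces, a path as in the statement satisfies
\begin{equation}\label{eq_weight}
1\leq e^{\lambda a-y}\prod_{j=1}^m\exp\Big(\frac{p\cdot z_j+|p|(\diam\cR_j'+\diam\cR_j)}{\ell}-\lambda\frac{\tau_j-\tau_{j-1}}s\Big).
\end{equation}
We sum the right-hand side over all such sequences and apply the Mecke formula.

\paragraph*{Step 1: Sum over the positions.}
Fix the clocks and the steps of the carriers. At most $(\ell+1+\diam\cR_1')^d$ translates of $\cR_1'$ meet $Q$. The sets $\cR_j$ and $\cR'_{j+1}$ must meet, which leaves $N_j=\cM_1(\cR_j,\cR_{j+1}')$ relative positions.

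For $d\geq5$ we need a better factor. Suppose that $k_j\geq1$, and that the $n$ waits following the jumps of the $j$-th exit piece last at most $s\ln t$ in total. We then call carrier $j$ \emph{regular}. If it passes the infection directly to carrier $j+1$, one of these $n$ waits overlaps one of the $n$ waits preceding the jumps of the next entry piece, at the same site. There are at most $2n$ overlapping pairs of waits, hence at most $2n$ such relative positions.

Otherwise the next particle of the path is not a carrier, and it is present on $\cR_j\cap\cR_{j+1}'$ during one of these waits. Since $hs\ln t\to0$, the mean number of such particles is at most $(\rho+o(1))|\cR_j\cap\cR_{j+1}'|$. These witnesses are distinct for distinct $j$. By the BK inequality, for regular carriers we may thus take
\[
N_j=\cM_q(\cR_j,\cR_{j+1}')+2n,
\]
for any fixed $q>1-e^{-\rho}$. For $d\leq4$, we call every carrier regular.

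\paragraph*{Step 2: Average over the steps.}
Each middle piece gives a factor $\hat\omega(p/\ell)^n$. The remaining spatial factors are
\[
f_j=N_j\exp\big(|p|(\diam\cR_j+\diam\cR_{j+1}')/\ell\big),\qquad1\leq j<m,
\]
and two end factors, with $\|f_0\|_{L^2}\leq C\ell^d$ and $\|f_m\|_{L^2}\leq C$. The $f_j$ of a given parity are independent. By Cauchy-Schwarz, $\EE\prod f_j\leq\prod\|f_j\|_{L^2}$.

Let $d\geq4$ and $\e>0$. If $\delta$ is small, $q$ is close to $1-e^{-\rho}$ and $t$ is large, Proposition~\ref{prop_cap} and H\"older's inequality give
\[
\|f_j\|_{L^2}\leq(1+\e)\,n\delta\cc
\]
for a regular carrier. For the others, $\|f_j\|_{L^2}\leq Cn\delta\cc$ with $C$ independent of $\delta$. For $d\leq3$, the bound $N_j\leq(1+\diam\cR_j+\diam\cR_{j+1}')^d$ gives $\|f_j\|_{L^2}\leq C\ell^d=Cn\cc$.

\paragraph*{Step 3: Average over the clocks.}
Given $\tau_{j-1}$, let $\tau_{j-1}+\sigma$ be the first jump of the entry piece after that time; we may assume $\sigma\leq W$. This jump is either the first of a complete piece, or the first jump of the particle after $\tau_{j-1}$. Thanks to the uniform offset and to Proposition~\ref{prop_jumps}, the sum of $e^{-\lambda\sigma/s}$ over the entry pieces contributes at most
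\[
(1+o(1))\,h\Big(\frac s{n\lambda}+\hat\Psi(\lambda/s)\Big)=(1+o(1))\frac{hs}{n\lambda}\big(1+\Gamma(1-\mu)\delta\lambda^\mu\big).
\]
Each middle piece gives a factor $\hat\Phi(\lambda/s)^n$, and $\hat\Phi(\lambda/s)^n\hat\omega(p/\ell)^n\to e^{-\delta G(\lambda,p)}$. If $k_j\geq1$, regularity is independent of these variables and has probability $1-o(1)$.

We sum over $k_j$ and use $hs\cc=1$. For $d\geq4$, each carrier contributes at most
\[
Z=(1+2\e)\,\frac\delta\lambda\,\big(1+\Gamma(1-\mu)\delta\lambda^\mu\big)\Big(C+\frac1{1-e^{-\delta G(\lambda,p)}}\Big).
\]
This tends to $(1+2\e)/(\lambda G(\lambda,p))$ as $\delta\to0$, so $Z<1$ for small $\e$ and $\delta$. For $d\leq3$, the same computation gives $Z\leq C\lambda^{\mu-1}<1$. The total is at most $e^{\lambda a-y}\,C\ell^d(n\delta\cc)^{-1}\sum_mZ^m$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_upper} for $d\geq4$]
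By \eqref{eq_v_high}, we can choose $\lambda$ and $|p|$ with $\lambda G(\lambda,p)>1$ and $\lambda<w|p|$. Apply Lemma~\ref{lem_first}, with $a=W/s\geq t^\eta$, to a fine finite net of directions and to polynomially many cubes.
\end{proof}

\subsection{Comparison with the continuum model for $d\leq3$}\label{ss_continuum}

Let $t_1$ be in the window. Index the steps of each particle from its first jump after $t_1$, and put
\[
Y^t(u)=S_{u\ell^2}/\ell,\qquad\Theta^t(u)=(T_{u\ell^2}-t_1)/s,\qquad\sigma=\Theta^t(0).
\]
By Proposition~\ref{prop_jumps}(iii) and \eqref{eq_sizes}, the intensity of $(\sigma,Y^t(0))$ converges to $\sigma^{-\mu}\dd\sigma\dd y$. For fixed $K$ and $M$, the particles with $\sigma\leq K$ and $|Y^t(0)|\leq M$ form a finite Poisson process. By the invariance principles, it converges in law to its counterpart in Subsection~\ref{ss_scales}. Along any sequence $t\to\infty$ we can therefore couple these processes so that, almost surely, the numbers of particles eventually agree, $Y^t\to Y$ locally uniformly, and $\Theta^t\to\Theta$ at continuity points.

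\begin{lem}[From discrete to continuum relays]\label{lem_usc}
Let $K,y>0$. Let $F^t(K,y)$ be the event that a relay in $[t_1,t_1+Ks]$ starts in $B(0,K\ell)$ and has a displacement of length at least $y\ell$. Then $\limsup_t\PP(F^t(K,y))\leq\PP(F(K,y))$, uniformly in $t_1$.
\end{lem}

\begin{proof}
We may stop the relay when its displacement reaches $y\ell$. By Proposition~\ref{prop_jumps}(v), particles with $|Y^t(0)|>M$ can then be ignored, up to an error that vanishes as $M\to\infty$.

Suppose that $F^t(K,y)$ occurs infinitely often in the coupling. Along a subsequence, the list of carriers is constant and the parameters $u_i\leq u_i'$ of the rides converge. Discard the rides with $u_i=u_i'$ and relabel. The remaining arcs concatenate. If $u'<u_i'$ and $u>u_{i+1}$ are continuity points, then $\Theta^t_i(u')\leq\Theta^t_{i+1}(u)$ eventually. Hence $\Theta_i(u_i'-)\leq\Theta_{i+1}(u_{i+1})$, and likewise $\Theta_m(u_m'-)\leq K$. So $F(K,y)$ occurs.
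\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_upper} for $d\leq3$]
It suffices to prove the bound with $w+3\e$ in place of $w$, for $\e\in(0,1)$. Cover the window by $N=\lceil W/Ks\rceil$ intervals of length $Ks$. Cover space by the balls of radius $K\ell$ centred on $K\ell\ZZ^d$. Split a relay into at most $2N$ \emph{legs} of two kinds:
\begin{itemize}
\item all the rides contained in one interval form a leg, with allowance $w$;
\item a ride that straddles $k\geq1$ endpoints of intervals is a leg, with allowance $\e k$.
\end{itemize}
Different legs use different particles. The \emph{excess} of a leg is the least integer $y\geq0$ such that its displacement has length at most $(\text{allowance}+y)K\ell$. The \emph{record} of the relay lists, for each leg, its kind, its first interval, $k$, $y$, and a ball containing its starting point.

Let $\delta\in(0,1)$. We claim that, for a suitable $K$ and large $t$, a leg with given data and excess $y\geq1$ exists with probability at most $\delta^y$. For the second kind, Proposition~\ref{prop_jumps}(v) gives the bound $Ce^{-cyK}$. For the first kind, Lemma~\ref{lem_first} gives $CK^de^{\lambda K-(y-1)K/2}$. This is at most $e^{-yK/4}$ when $K$ is large and $y$ exceeds a constant $y_0$. For $y\leq y_0$ we use Lemma~\ref{lem_usc}: since $w>v$, there are arbitrarily large $K$ with $\PP(F(K,wK))<\delta^{y_0}$. The claim follows.

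The numbers $k$ add up to at most $N$. The balls of consecutive legs are at most $(w+k+y+2)K\ell$ apart. Given the first ball, there are thus at most $C^{N+Y}$ records of total excess $Y$, where $C$ depends only on $d$ and $w$. By the BK inequality, a relay with $Y\geq\e N$ starts from this ball with probability at most
\[
\sum_{Y\geq\e N}C^{N+Y}\delta^Y\leq e^{-N},
\]
provided $\delta$ is small. Every other relay has a displacement of length at most $(w+2\e)NK\ell$. As $N\geq t^\eta$, a union bound over the first ball ends the proof.
\end{proof}

\section{Lower bound on the speed}\label{sec_lower}

The counterpart of Theorem~\ref{thm_upper} reads as follows.

\begin{thm}\label{thm_lower}
Let $0<w<v$. With overwhelming probability, the following holds for all sites $x,y\in B(0,t^2)$ with $|x-y|\leq wW\ell/s$. If a sleeper at $x$ is infected at time $t$, then $y$ is visited by an infected particle during the window.
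\end{thm}

Subsection~\ref{ss_crossings} introduces passage times and shows that they are almost subadditive. Subsection~\ref{ss_fast} builds fast paths with a probability that is small, but independent of their length. Subsection~\ref{ss_constant} combines the two.

\subsection{Seeds, clouds and crossings}\label{ss_crossings}

Fix $\zeta>0$. We work with an auxiliary system, in which an immobile particle, called an \emph{anchor}, sits at each site of a deterministic set $\cZ$. We say that $\cZ$ is \emph{dense at} $z\in\RR^d$ if $|\cZ\cap B(z,\ell)|\geq\zeta\ell^d$. A \emph{seed at} $z$ is a subset of $\cZ\cap B(z,\ell)$ which a walk from any site of $B(z,3\ell)$ hits within $\ell^2$ steps with probability at least $c_0\varpi$. The constant $c_0=c_0(\zeta)>0$ is given by the next lemma.

\begin{lem}[Creating a seed]\label{lem_seed}
Suppose that $c_0$ is small, that $\cZ$ is dense at $z$, and that $S_0\in B(z,3\ell)$. Then $S[0,\ell^2]\cap\cZ\cap B(z,\ell)$ is a seed at $z$ with probability at least $c_0$.
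\end{lem}

\begin{proof}
Let $\nu$ be the occupation measure restricted to this set. We have $\EE|\nu|\geq c\zeta\ell^2$ and $|\nu|\leq\ell^2+1$. Using also Markov's inequality for the energy, we find that $|\nu|\geq c\ell^2$ and $\cE_\ell(\nu)\leq C\ell^4/\cc$ with probability bounded below. Now apply Proposition~\ref{prop_hit}.
\end{proof}

In particular, $\cZ\cap B(z,\ell)$ is itself a seed. For $d\geq4$, every seed has capacity at least $c\,\cc$, by \eqref{eq_potential}.

The \emph{$\kappa$-cloud on $(D,t_1)$} consists of the particles located in $D$ at time $t_1$, each kept independently with probability $\kappa$. Clouds on disjoint sets at the same time are independent. A $(\kappa+\kappa')$-cloud splits into independent clouds of intensities $\kappa$ and $\kappa'$.

For $x,y\in\RR^d$, let $L(x,y)=B(x,|x-y|)\cap B(y,|x-y|)$. This lens lies between the hyperplanes orthogonal to $[x,y]$ at $x$ and at $y$, and it contains the lens of any sub-segment. A \emph{crossing of scale $r\geq1$} consists of:
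\begin{itemize}
\item points $x,y$ with $|x-y|=r\ell$, and a time $t_1\geq t$ with $t_1+r^{1+\eta}s\leq t+W$;
\item a set $\cZ$ which is dense at every point of $L(x,y)$, and a seed $A$ at $x$.
\end{itemize}
Its \emph{domain} $D$ is the $r^{0.6}\ell$-neighbourhood of $L(x,y)$. To run the crossing \emph{at intensity $\kappa$}, we keep only the anchors and the $\kappa$-cloud on $(D,t_1)$, and we infect the anchors of $A$ at time $t_1$. The \emph{passage time} $\TT$ is the least $a\geq0$ such that a seed at $y$ is infected at time $t_1+as$, truncated at $r^{1+\eta}$.

In the next three lemmas we are given a crossing of large scale $r$, and $b=\eta(1-\mu)/4$.

\begin{lem}[Renewing a cloud]\label{lem_renew}
Let $t_1\leq t_2\leq t_1+r^{1+\eta}s$, and let $D''$ contain the $\frac14r^{0.6}\ell$-neighbourhood of $D'$. From the $(\kappa+r^{-b})$-cloud on $(D'',t_1)$ one can extract a family whose trajectories after $t_2$ have the law of those of the $\kappa$-cloud on $(D',t_2)$.
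\end{lem}

\begin{proof}
Consider a particle located in $D'$ at time $t_2$, and condition on its future. By Proposition~\ref{prop_jumps}(iv) with $1/\lambda=r^{1+\eta}s$, it was in $D''$ at time $t_1$ with probability at least $1-e^{-r^c}$. The intensity of the available futures is thus at least $(\kappa+r^{-b})(1-e^{-r^c})\geq\kappa$ times the full one. An independent thinning gives the result.
\end{proof}

\begin{lem}[Slow crossing]\label{lem_slow}
Let $z,z'\in L(x,y)$ and $t_1\leq t_2\leq t_1+r^{1+\eta}s$. Suppose that a given seed at $z$ is infected at time $t_2$. Use only the $r^{-b}$-cloud at time $t_1$ on the $r^{0.6}\ell$-neighbourhood of $[z,z']$. With probability at least $1-e^{-r^c}$, a seed at $z'$ is infected within a time
\[
2\big(|z-z'|/\ell+2\big)r^{\eta/2}s.
\]
If $d\leq3$, then at least one anchor of a prescribed seed at $z'$ is infected as well.
\end{lem}

\begin{proof}
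Put $M=r^{\eta/2}$ and $\tau_i=t_2+2iMs$. Take points $z=z_0,\dots,z_k=z'$ on the segment, at most $\ell$ apart, with $k=\lceil|z-z'|/\ell\rceil$. Consider the particles of the cloud that are in $B(z_i,\ell)$ at time $\tau_i$ and have jumped during $[\tau_i-Ms,\tau_i]$. By Proposition~\ref{prop_jumps}(ii) and (iv), their number is Poisson with mean at least
\[
c\,r^{-b}\ell^dh\,(Ms)^{1-\mu}=c\,r^b/\varpi .
\]
It exceeds half of its mean outside an event of probability $e^{-cr^b}$.

Condition on the past up to $\tau_i$, and suppose that a seed at $z_i$ is infected. These particles evolve independently. Each one jumps before $\tau_i+Ms$ with probability at least $1-\Psi(2Ms)/\Psi(Ms)\geq c$. It then makes $2\ell^2$ jumps within a time $s$ with probability at least $c$. With probability at least $c_0^2\varpi$, these jumps hit the infected seed and afterwards create a seed at $z_{i+1}$. So each step fails with probability at most $2e^{-cr^b}$, and there are $O(r)$ steps.

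For $d\leq3$ we add one step, in which a particle hits the infected seed at $z'$ and then the prescribed one. This has probability at least $c_0^2$ for each particle that makes its $2\ell^2$ jumps.
\end{proof}

In particular, at any fixed intensity the truncation is reached with probability at most $e^{-r^c}$. Let $a(t,r,\kappa)$ be the supremum of $\EE\TT/r$ over all crossings of scale $r$ run at intensity $\kappa$. It is non-increasing in $\kappa$.

\begin{lem}[Splitting]\label{lem_split}
Let $\kappa$ be bounded away from $0$, let $2\leq n\leq r^{0.1}$, and put $r'=(r-(n-1)r^{0.7})/n$. Run the crossing at intensity $\kappa+2r^{-b}\leq1$. There are random variables $\TT_1,\dots,\TT_n\in[0,r'^{1+\eta}]$ such that
\[
\EE[\TT_i\mid\TT_1,\dots,\TT_{i-1}]\leq r'a(t,r',\kappa),\qquad
\PP\Big(\TT>\sum_i\TT_i+r^{0.9}\Big)\leq e^{-r^c}.
\]
\end{lem}

\begin{proof}
Cut $[x,y]$ into $n$ segments of length $r'\ell$, separated by gaps of length $r^{0.7}\ell$. Split the cloud into two clouds of intensities $\kappa+r^{-b}$ and $r^{-b}$. To each segment assign the particles of the first cloud that lie, at time $t_1$, within $r^{0.6}\ell$ of its lens. To each gap assign the particles of the second cloud that lie within $r^{0.6}\ell$ of it. These $2n-1$ families are independent.

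We traverse the segments and the gaps in order. Each stage uses only its own family, and starts from the seed produced by the previous stage at the time when it is produced. This seed and this time are independent of the family. For a segment, Lemma~\ref{lem_renew} applies, because $r'^{0.6}\leq\frac34r^{0.6}$. Given the previous stages, it provides a crossing of scale $r'$ at intensity $\kappa$, whose passage time we call $\TT_i$. For a gap, Lemma~\ref{lem_slow} gives a duration of at most $r^{0.8}s$.

If a truncation is reached or a gap takes longer, we stop and set the remaining $\TT_i$ to $0$. This has probability at most $e^{-r^c}$. All the times involved are admissible, since $nr'^{1+\eta}+r^{0.9}\leq r^{1+\eta}$.
\end{proof}

We define the non-increasing function
\[
\alpha(\kappa)=\limsup_{r_0\to\infty}\ \limsup_{t\to\infty}\ \sup_{r_0\leq r\leq3r_0}a(t,r,\kappa).
\]

\begin{prop}[Upper tail of the passage time]\label{prop_tail}
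Let $0<\kappa<\kappa'\leq1$ and $\e>0$. Then $\alpha(\kappa)<\infty$. Moreover, there are $r_1$ and $t_0$ such that, for $t\geq t_0$, every crossing of scale $r\geq r_1$ run at intensity $\kappa'$ satisfies
\[
\PP\big(\TT>(\alpha(\kappa)+\e)r\big)\leq e^{-r^c}.
\]
\end{prop}

\begin{proof}
Lemma~\ref{lem_split} with $n=2$ gives $a(t,r,\kappa+2r^{-b})\leq a(t,r',\kappa)+2r^{-0.1}$, where $r/3\leq r'\leq r/2$. Let $\kappa<\kappa''<\kappa'$. If $r_0$ is large, iteration yields
\[
\sup_{r\geq r_0}a(t,r,\kappa'')\leq\sup_{r_0\leq r\leq3r_0}a(t,r,\kappa)+Cr_0^{-0.1}.
\]
The right-hand side is at most $(3r_0)^\eta+C$. As $\kappa$ and $\kappa''$ are arbitrary, $\alpha$ is finite on $(0,1]$. For large $r_0$ and then large $t$, the right-hand side is at most $\alpha(\kappa)+\e/2$.

Now apply Lemma~\ref{lem_split} with $\kappa''$ and $n=r^{0.1}$. By the Azuma-Hoeffding inequality, $\sum\TT_i$ exceeds $(\alpha(\kappa)+3\e/4)r$ with probability at most $\exp(-cnr^{-2\eta})$. Since $2\eta<0.1$, the result follows.
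\end{proof}

\begin{cor}[Short crossings]\label{cor_short}
For each $\kappa_1>0$ there is $C_1\geq1$ with the following property. Fix $\e\in(0,1/2)$, and consider a crossing of large scale $r$, with $t$ large. Let $L(z,z')\subset L(x,y)$ and $|z-z'|\leq\e r\ell$. Suppose that a given seed at $z$ is infected at a given time in $[t_1,t_1+\frac12r^{1+\eta}s]$. Then the $\kappa_1$-cloud on $(D,t_1)$ infects a seed at $z'$ within a time $C_1\e rs$, with probability at least $1-e^{-r^c}$.
\end{cor}

\begin{proof}
If $|z-z'|\leq r^{0.7}\ell$, use Lemma~\ref{lem_slow}. Otherwise use Lemma~\ref{lem_renew}, and Proposition~\ref{prop_tail} at intensity $\kappa_1/2$. One can take $C_1=\alpha(\kappa_1/4)+1$.
\end{proof}

\subsection{Existence of fast paths}\label{ss_fast}

Anchors play no role in this subsection.

\begin{prop}\label{prop_fast}
Let $0<w<v$. There is $\kappa<1$ such that, for every $\e\in(0,1)$, there is $c_\e>0$ with the following property for all large $r_0$ and all $t\geq t_0(r_0)$.

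Let $r\in[r_0/2,3r_0]$ and $|x-y|=r\ell$, and let $t_2$ be in the window. If $d\leq3$, let $A=B(x,\e r\ell)$. If $d\geq4$, let $A$ be any subset of $B(x,\ell)$ of capacity at least $\e\cc$. Consider the $\kappa$-cloud at time $t_2$ on
\[
B\big(x,(1+\e)r\ell\big)\cap B\big(y,(1+\e)r\ell\big).
\]
With probability at least $c_\e$, it contains an infection path in $(t_2,t_2+rs/w]$ that begins with a jump into $A$ and ends with a jump into $B(y,\e r\ell)$.
\end{prop}

In both cases we first work with the $\kappa$-cloud on the whole space, and we localize at the end. In these proofs, sleepers are the particles of this cloud that do not jump during $[t_2,t_2+W]$. They are independent of the other particles, and their density tends to $\kappa\rho$.

\begin{proof}[Proof for $d\leq3$]~

\paragraph*{Step 1: A fast continuum relay.}
Multiplying the intensity of the continuum model by $\kappa$ amounts to dilating time by $a=\kappa^{-2/(2+(d-2)\mu)}$ and space by $a^{\mu/2}$. This multiplies speeds by $\kappa^\theta$. Choose $\kappa<1$ and $w'$ with $w<w'<\kappa^\theta v$. By \eqref{eq_v_low}, with probability bounded below for all large $r$, a continuum relay in $[0,r/w']$ starts in $B(0,Cr)$ and has diameter at least $r$.

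Stop it when its diameter reaches $r$, and keep the part between two points at distance $r$. We obtain a relay from some $\bar x\in B(0,Cr)$ to some $\bar y$, with $|\bar x-\bar y|=r$, which stays in $L(\bar x,\bar y)$. The possible pairs $(\bar x,\bar y)$ are covered by $C_\e$ sets of diameter $\e r/4$, and the model is invariant under isometries. Hence, with probability at least $3c_\e$, there is such a relay with $\bar x$ and $\bar y$ within $\e r/4$ of any two prescribed points at distance $r$.

\paragraph*{Step 2: Transfer of one junction.}
By compactness and translation invariance, we may argue along a sequence $t\to\infty$ for which $x/\ell$ and $y/\ell$ converge. We use the coupling of Subsection~\ref{ss_continuum}. Take two particles, labelled $1$ and $2$. Take bounded intervals $I'\subset(0,\infty)$ and $I\subset[0,\infty)$, relatively open and with rational endpoints. Define the events
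\begin{align*}
\mathcal H&=\big\{\exists\,u'\in I',\,u\in I:\ Y_1(u')=Y_2(u),\ \Theta_1(u'-)\leq\Theta_2(u)\big\},\\
\mathcal H^t&=\big\{\exists\,j'\in\ell^2I',\,j\in\ell^2I:\ S^1_{j'}=S^2_j\text{ carries a sleeper},\ T^1_{j'}\leq T^2_j\big\}.
\end{align*}
We claim that $\PP(\mathcal H\setminus\mathcal H^t)\to0$.

Fix $\e'>0$ and $k$, and take the corresponding $\xi$ from Proposition~\ref{prop_uniform}. Let $j_0$ be the first index with $[j_0,j_0+\e'\ell^2]\subset\ell^2I$ for which there is $j_0'$ such that
\[
[j_0'-\e'\ell^2,j_0']\subset\ell^2I',\qquad|S^2_{j_0}-S^1_{j_0'}|\leq\xi\ell,\qquad T^1_{j_0'}\leq T^2_{j_0}.
\]
On $\mathcal H$, we can slightly decrease $u'$ and increase $u$. The inequality between times then becomes strict, because subordinators of this type are strictly increasing. So $j_0$ exists for large $t$, except on a part of $\mathcal H$ whose probability vanishes as $\e'\to0$.

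Given $S^1$ and both clocks, $j_0$ is a stopping time for $S^2$. By Proposition~\ref{prop_uniform}, outside an event of probability $2\e'$, the sets $S^1[j_0'-\e'\ell^2,j_0']$ and $S^2[j_0,j_0+\e'\ell^2]$ then share $k$ sites. Particle $1$ reaches these sites first, and one of them carries a sleeper with probability at least $1-e^{-ck}$. Letting $\e'\to0$ and $k\to\infty$ proves the claim.

\paragraph*{Step 3: Conclusion.}
There are countably many pairs of particles and intervals. Along a subsequence, almost surely, each $\mathcal H$ that occurs implies the corresponding $\mathcal H^t$ for large $t$. On $\mathcal H^t$, the sleeper passes the infection from particle $1$ to particle $2$.

Given a continuum relay, choose small disjoint intervals around its parameters $u_i<u_i'$, and stop the last ride slightly before $u_m'$. We obtain infection paths that follow the relay as closely as we wish. Step~1 thus gives the required path with probability at least $2c_\e$, and this path stays within $(1+\e/2)r\ell$ of both $x$ and $y$. By Proposition~\ref{prop_jumps}(v), all its particles were within $\e r\ell/2$ of the path at time $t_2$, outside an event of probability $Ce^{-cr}$.
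\end{proof}

\begin{proof}[Proof for $d\geq4$]
Let $\mathbf e=(y-x)/|y-x|$ and $w<w'<v$. Put $q=1-e^{-\kappa^2\rho}$. After discarding some sleepers, we may assume that the sites carry one independently with probability $q$. Set $\bar\kappa=\kappa$ if $d=4$, and $\bar\kappa=\kappa\gamma_d(q)/\gamma_d(1-e^{-\rho})$ if $d\geq5$. By \eqref{eq_v_high}, the supremum below is less than $1$, so we can fix $\kappa<1$ such that
\begin{equation}\label{eq_kappa}
\bar\kappa>\sup_{p\geq0}\ w'p\,G(w'p,p\mathbf e).
\end{equation}

\paragraph*{Step 1: A branching random walk.}
Let $\delta\in(0,\e)$ and $M=\delta^{-2}$. An individual at $(z,\tau)\in\RR^d\times\RR$ receives \emph{visitors} at the times $\tau+\sigma$, where $\sigma$ runs over a Poisson process of rate $\bar\kappa\delta$ on $[\delta^{1/6},M]$. Each visitor has its own Brownian motion $Y$ and subordinator $\Theta$, as in Subsection~\ref{ss_scales} but started at $0$. For $1\leq j\leq M$, it produces a child at
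\[
\big(z+Y(j\delta),\ \tau+\sigma+\Theta(j\delta)\big),
\]
provided that $\diam Y[(j-1)\delta,j\delta]<\delta^{1/3}$, $|Y(j\delta)|<M$ and $\Theta(j\delta)<M$.

Let $m_\delta(p)=\EE\sum e^{p(z\cdot\mathbf e-w'\tau)}$, where the sum is over the children of $(0,0)$. Suppose that $\delta\to0$ and $p\to p_0\in[0,\infty)$. By Fatou's lemma for these Riemann sums and by \eqref{eq_kappa},
\[
\liminf m_\delta(p)\geq\bar\kappa\int_0^\infty e^{-w'p_0\sigma}\dd\sigma\int_0^\infty e^{-uG(w'p_0,p_0\mathbf e)}\dd u>1 .
\]
If instead $p\to\infty$, then $m_\delta(p)\to\infty$, because the mean number of children with $z\cdot\mathbf e-w'\tau>1$ stays bounded below. We fix $\delta$ so small that $m:=\min_{p\geq0}m_\delta(p)>1$ and $\delta^{1/6}\leq\e w'/8$.

Tilt the mean offspring measure by $e^{p(z\cdot\mathbf e-w'\tau)}$ at the minimizing $p$, and normalize it. By symmetry, and since $m_\delta'(p)\geq0$, the resulting law has mean
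\[
\mathbf m=(\bar w\bar\tau\mathbf e,\bar\tau),\qquad\bar w\geq w',\qquad\bar\tau\geq\delta^{1/6}.
\]
We now follow Biggins \cite{Biggins}. Let $\e'>0$ be small. By the law of large numbers for the tilted law, the mean number of descendants of generation $N$ within $\e'N$ of $N\mathbf m$ is at least $\frac12m^Ne^{-C\e'N}$. This exceeds $1$ for a large fixed $N$. Repeating this selection every $N$ generations defines a supercritical Galton-Watson process.

We keep at most $r$ members in each of its generations. Once there are $r$ members, the next generation has fewer with probability at most $e^{-cr}$. Hence, with probability at least $3c_\e$ independent of large $r$, there is a line of descent up to generation $k^*=r/(\bar w\bar\tau)$ whose $k$-th member is within $\e'k+C$ of $k\mathbf m$. Finding it requires examining $O(r^2)$ individuals on average.

\paragraph*{Step 2: Embedding in the particle system.}
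Here $r$ is bounded and $t\to\infty$. Put $n=\delta\ell^2$ and $n'=n/\sqrt{\ln n}$. We first describe an ideal discrete version of Step~1.

The root has time $t_2$ and carries a subset $A_0=P_0$ of $A$ whose capacity is equivalent to $\bar\kappa\delta\cc/\kappa$. A visitor is a walker, whose first $Mn$ steps are cut into $M$ pieces. Number all pieces in the order in which they are generated. Let $P_i$ be the range of piece $i$ without its first $n'$ steps, and let $A_i$ be the set of sites of $P_i$ that carry a sleeper. Put $U_i=P_0\cup\dots\cup P_{i-1}$. A piece is an individual if it satisfies the rescaled conditions of Step~1. Its position and its time $\tau_i$ are those of its last jump. Its visitors are fresh walkers, started from the points $(z,\tau)$ of a Poisson process of intensity
\begin{equation}\label{eq_visitors}
\kappa\,e_{A_i\cup U_i}(z)\,h(\tau)\dd\tau,\qquad z\in A_i,\quad\tau\in I_i:=\tau_i+s[\delta^{1/6},M].
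\end{equation}

Let $f_i(z)$ be the probability that a walk from $z$ hits $U_i$. Along piece $i$, the process $f_i(S_j)$ is a supermartingale. By \eqref{eq_potential}, its conditional mean at step $n'$ is at most $C\cp(U_i)\,n'^{\,1-d/2}$. This tends to $0$ in probability, since $\cp(U_i)/\cc$ is tight. The maximal inequality gives
\begin{equation}\label{eq_far}
\max_{P_i}f_i\to0\quad\text{in probability.}
\end{equation}
In particular, $P_i$ misses $U_i$ with probability tending to $1$, and then its sleepers have not been examined before. Proposition~\ref{prop_cap} yields $\kappa\cp(A_i)/\cc\to\bar\kappa\delta$ in probability. Testing \eqref{eq_potential} with $e_{A_i}+e_{U_i}$, we get
\[
\cp(A_i)\geq\sum_{z\in A_i}e_{A_i\cup U_i}(z)\geq\cp(A_i\cup U_i)-\cp(U_i)\geq\cp(A_i)\Big(1-2\max_{P_i}f_i\Big).
\]
As $hs\cc=1$, the rate of visitors in the unit $s$ tends to $\bar\kappa\delta$. Record the displacement of each child from the starting point of its visitor. By the invariance principles, any fixed number of generations of the ideal process then converges in law to that of Step~1.

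We now find these visitors among the actual particles. Let $\mathcal C_i$ be the set of trajectories that never visit $U_i$ and enter $A_i$ for the first time during $I_i$. These sets are disjoint, since $A_i\subset U_j$ for $j>i$. Each one is determined by what has been examined before. Given that information, the particles in $\mathcal C_i$ thus form a Poisson process with the original intensity. By Proposition~\ref{prop_jumps}(ii), the intensity of their entrance points, entrance times and futures dominates the ideal one \eqref{eq_visitors}, restricted to the futures that avoid $U_i$. By \eqref{eq_far}, this restriction removes a vanishing mass. So we can couple the two processes in such a way that, with probability tending to $1$, all the ideal visitors are actual particles.

\paragraph*{Step 3: Conclusion.}
Each visitor of an individual other than the root meets a sleeper that was infected by the previous visitor. The line of descent of Step~1 therefore gives an infection path, with probability at least $2c_\e$. The true positions differ from those of Step~1 only through the entrance points. In the unit $\ell$, the total difference is at most
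\[
1+k^*\delta^{1/3}\leq1+\e r/8 .
\]
If $\e'$ is small and $r$ is large, all the individuals of the line are within $\e r\ell/2$ of $[x,y]$. The last one is in $B(y,\e r\ell)$, and its time is before $t_2+rs/w$.

It remains to localize the visitors. Consider an individual at position $z$. By Proposition~\ref{prop_jumps}(v), the particles that reach $B(z,2\ell)$ within a time $Crs$, coming from a distance $\e r\ell/4$ at time $t_2$, have mean number at most $C\varpi^{-1}e^{-cr}$. By \eqref{eq_potential}, each then hits $A_i$ with probability at most $C\cp(A_i)\ell^{2-d}$. With probability tending to $1$, this is at most $C\varpi$ for all the examined individuals. So the probability that any of them has such a visitor is at most $Cr^2e^{-cr}+o(1)$.
\end{proof}

\subsection{Identification of the time constant}\label{ss_constant}

\begin{prop}\label{prop_alpha}
Let $0<w<v$. There is $\kappa_0<1$, independent of $\zeta$, such that $\alpha(\kappa)\leq1/w$ for all $\kappa\in(\kappa_0,1]$.
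\end{prop}

\begin{proof}
Take $w<w'<v$, and let $\kappa_*$ be the intensity given by Proposition~\ref{prop_fast} for $w'$. Put $\kappa_1=(1-\kappa_*)/7$ and $\kappa_0=\kappa_*+6\kappa_1$. We first show that there is $c_*\in(0,1)$ such that
\begin{equation}\label{eq_base}
\PP(\TT\leq r/w)\geq c_*
\end{equation}
for all large $r_0$, all $t\geq t_0(r_0)$, and all crossings of scale $r\in[r_0,3r_0]$ run at intensity $\kappa_0$.

Split the cloud into a main cloud of intensity $\kappa_*+\kappa_1$ and five auxiliary clouds of intensity $\kappa_1$. Let $C_1$ be as in Corollary~\ref{cor_short}. Fix $\e\in(0,1/4)$ with $1/w'+6C_1\e\leq1/w$, and put
\begin{gather*}
x'=x+\e(y-x),\qquad y'=y-\e(y-x),\qquad t_2=t_1+3C_1\e rs,\qquad t_3=t_2+rs/w',\\
B_1=B(x',\e r\ell/4),\qquad B_2=B(y',\e r\ell/4).
\end{gather*}
We apply Proposition~\ref{prop_fast} between $x'$ and $y'$. We take its parameter smaller than $\e/4$, and for $d\geq4$ so small that every seed satisfies the capacity condition. The region in that proposition lies in $L(x,y)$, and so do $B_1$ and $B_2$. By Lemma~\ref{lem_renew}, the main cloud contains the fast path with probability at least $c$.

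\paragraph*{Step 1: A seed at the end of the path.}
Consider the earliest jump that ends such a path. This property depends only on the trajectories up to that jump. By the Mecke formula, the jumping particle continues as a fresh walker from its position $z'\in B_2$. By Lemma~\ref{lem_seed}, it infects a seed at $z'$ before $t_3+s$ with conditional probability at least $c$.

If $d\geq4$, the first auxiliary cloud infects a seed at $x'$ before $t_2$ with probability at least $1-e^{-r^c}$, by Corollary~\ref{cor_short}. This seed is independent of the main cloud, and we use it as the set $A$ of Proposition~\ref{prop_fast}. In this case we go directly to Step~3.

\paragraph*{Step 2: Infecting the beginning of the path for $d\leq3$.}
Call a jump of the main cloud into $B_1$ after time $t_2$ \emph{useful} if infecting the particle at that instant, and nothing else, makes the main cloud infect a seed at a site of $B_2$ before $t_3+s$. By Step~1, a useful jump exists with probability at least $c$. Consider the last one, and let $z$ be its arrival site. Being the last useful jump depends only on the trajectories from that jump onwards. By the Mecke formula, the past of the particle is thus described by Proposition~\ref{prop_jumps}(ii), conditioned on the particle being in $D$ at time $t_1$. That condition has probability at least $1-e^{-r^c}$.

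Since $h$ is non-increasing, the $\ell^2$ preceding jumps take place within a time $s$ with probability at least $\PP(T_{\ell^2}\leq s)\geq c$. By Lemma~\ref{lem_seed} for the reversed walk, they cover a seed $A'$ at $z$ with probability at least $c_0$. On this event, the particle is infected at its useful jump as soon as one anchor of $A'$ is infected by time $t_2-s$.

The point $z$ and the seed $A'$ depend only on the main cloud. We use two auxiliary clouds to go from $x$ to $x'$ and from $x'$ to $z$, by Corollary~\ref{cor_short}. We use a third one to reach $A'$, by Lemma~\ref{lem_slow}. This is done before $t_2-s$ with probability at least $1-3e^{-r^c}$.

\paragraph*{Step 3: Conclusion.}
The last two auxiliary clouds lead from $z'$ to $y'$ and from $y'$ to $y$. The total duration is at most $(1/w'+6C_1\e)rs$, which proves \eqref{eq_base}.

Let $\kappa_0\leq\kappa<\kappa'\leq1$. At intensity $\kappa'$, both \eqref{eq_base} and Proposition~\ref{prop_tail} apply to $\TT\leq r^{1+\eta}$. Taking expectations gives
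\[
\big(\alpha(\kappa')-1/w\big)_+\leq(1-c_*)\big(\alpha(\kappa)-1/w\big)_+ .
\]
The constant $c_*$ does not depend on $\kappa$ or $\kappa'$, and $\alpha(\kappa_0)<\infty$. We conclude by iterating along arbitrarily fine subdivisions of $[\kappa_0,\kappa]$.
\end{proof}

\subsection{Conclusion of the proof}\label{ss_conclusion}

To pass from seeds to individual sites, a rough estimate is enough.

\begin{lem}[Local filling]\label{lem_fill}
With overwhelming probability, the following holds for all sites $x\in B(0,2t^2)$ and all $t_1\in[t,t+W-t^{1-10\eta}]$. If a sleeper at $x$ is infected at time $t_1$, then every site of $B(x,2\ell)$ is visited by an infected particle during $[t_1,t_1+t^{1-10\eta}]$.
\end{lem}

\begin{proof}
Let $\Delta=t^{2(1-\mu)/(2-\mu)+\eta}$. During an interval of length $\Delta$, the mean number of jumps into a site $z$ is at least $ch\Delta$. A walker started at $z$ makes on average at most
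\[
\sum_jp_j(0,0)\,\PP(T_j\leq\Delta)\leq C\sum_j(j+1)^{-1/2}e^{-cj\Delta^{-\mu}}\leq C\Delta^{\mu/2}
\]
visits to $z$ within a time $\Delta$. So the number of distinct particles that jump into $z$ is Poisson, with mean at least $ch\Delta^{1-\mu/2}\geq ct^{\eta/2}$. If $|z'-z|\leq\ln^3t$, each of them goes on to visit $z'$ within a time $\Delta$ with probability at least $(\ln t)^{-C}$.

Cut the window into slots of length $2\Delta$. With overwhelming probability, in each slot and for each such pair in $B(0,3t^2)$, some particle visits $z$ and then $z'$. With overwhelming probability, there is also a sleeper within $\ln^2t$ of every point of this ball. Going from sleeper to sleeper, the infection reaches any site of $B(x,2\ell)$ in at most $\ell$ slots. Finally, $\ell\Delta\leq Ct^{1-\mu^2/(2-\mu)+\eta}\leq Ct^{1-14\eta}$ by \eqref{eq_sizes}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_lower}]
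Let $w<w'<v$. Take $\kappa_0$ from Proposition~\ref{prop_alpha} for $w'$, and let $\kappa_0<\kappa<\kappa'<1$. Set aside an independent fraction $1-\kappa'$ of the particles, and use its sleepers as anchors. For a suitable $\zeta>0$, they are dense at every point of $B(0,3t^2)$ with overwhelming probability. We condition on them.

Put $r_t=t^{1-3\eta}/s\geq t^\eta$. Join $x$ to $y$ by a broken line of length at most $|x-y|+2r_t\ell$, made of $O(t^{2\eta})$ segments with lengths in $[r_t\ell,2r_t\ell]$. To a segment of length $r\ell$ allot a time $(1/w'+\e)rs$. To each vertex allot a time $t^{1-10\eta}$. For small $\e$ the total is at most $(1-c)W$. As $(2r_t)^{1+\eta}s=o(W)$, all these crossings fit in the window.

At each vertex $z$, Lemma~\ref{lem_fill} infects all of $\cZ\cap B(z,\ell)$, which is a seed. From this deterministic seed, the next segment is crossed in the allotted time with probability at least $1-e^{-r_t^c}$, by Propositions~\ref{prop_tail} and~\ref{prop_alpha}. At the last vertex, Lemma~\ref{lem_fill} gives the visit to $y$. A union bound over $x$, $y$ and the segments ends the proof.
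\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main} and Corollary~\ref{cor_number}]~

\paragraph*{Step 1: The constant $v$ is positive and finite.}
Only $d\leq3$ needs an argument. The previous proof, with $\kappa=1/2$, $\kappa'=3/4$ and only the finiteness of $\alpha$, gives the conclusion of Theorem~\ref{thm_lower} for some $w>0$. Theorem~\ref{thm_upper} then excludes $v=0$. If $v$ were infinite, Theorem~\ref{thm_lower} would hold for every $w$, contradicting Lemma~\ref{lem_first}.

\paragraph*{Step 2: The outer bound.}
Consider the consecutive windows starting at the times $\tau_1=1$ and $\tau_{i+1}=\tau_i+\tau_i^{1-\eta}$. Let $D_i$ be the value of $W\ell/s$ at time $\tau_i$, for large $i$. Then
\begin{equation}\label{eq_sum}
D_i=\tau_i^{\chi-\eta+o(1)},\qquad v\sum_{\tau_i\leq t}D_i\sim R(t).
\end{equation}
By the Borel-Cantelli lemma, events of overwhelming probability occur almost surely for all but finitely many windows. By Lemma~\ref{lem_crude}, almost surely $\cV(t)$ is always finite and is eventually contained in $B(0,t^2)$. Let $w>v$. By Theorem~\ref{thm_upper}, its radius eventually grows by at most $wD_i$ during window $i$. The outer bound follows from \eqref{eq_sum}.

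\paragraph*{Step 3: Two facts about individual particles.}
Almost surely, for all large integers $n$:
\begin{enumerate}
\item[(a)] every particle that visits $B(0,2n)$ during $[0,n]$ moves by at most $n^{3\mu/4}=o(R(n))$ during that time;
\item[(b)] every particle that starts in $B(0,2n)$ is a sleeper of a window contained in $[n-n^{1-\eta/2},n]$.
\end{enumerate}
Fact (a) follows from Proposition~\ref{prop_jumps}(iv) with $\lambda=1/n$. For (b), put $W=n^{1-\eta}$. A fresh walker begins a wait longer than $2W$ before time $2W$ with probability at least $\rho^{-1}\Psi(2W)\int_0^{2W}h\geq c$. Hence, whatever its past, a particle stays still for a time $2W$ within a given interval of length $6W$ with probability at least $c$. Such a pause covers a window. So (b) fails for a given particle with probability at most $\exp(-cn^{\eta/2})$.

\paragraph*{Step 4: The inner bound.}
Let $w<v$. By (b), an initially infected particle is a sleeper of some arbitrarily late window $i_0$, at a site $x_0\in B(0,\tau_{i_0})$. By Theorem~\ref{thm_lower}, all the sites of $B(x_0,wD_{i_0})$ are visited by infected particles during this window.

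Suppose that all the sites of $B(x_0,\varrho_i)$ are so visited during window $i$. By Proposition~\ref{prop_jumps}(iii), with overwhelming probability every point of $B(0,\tau_i^2)$ is within $\ln^2\tau_i$ of a particle that sleeps through both windows $i$ and $i+1$. Those in $B(x_0,\varrho_i)$ are infected at time $\tau_{i+1}$. By Theorem~\ref{thm_lower}, we can take
\[
\varrho_{i+1}=\varrho_i+wD_{i+1}-2\ln^2\tau_i .
\]
By \eqref{eq_sum}, $\varrho_i\sim(w/v)R(\tau_i)$, which gives the inner bound.

Take a particle located in $B(0,(1-\e)R(t))$ at time $t$. By (a) and (b), it slept through a window at a time $(1-o(1))t$ before $t$, at a site of $B(0,(1-\e/2)R(t))$. If $w$ is close to $v$, that site was visited by an infected particle during this window. So the particle is infected, and Theorem~\ref{thm_main} is proved.

Finally, by (a), the particles infected at time $t$ include those that started in $B(0,(1-2\e)R(t))$, and they all started in $B(0,(1+2\e)R(t))$. The law of large numbers for the initial configuration gives Corollary~\ref{cor_number}.
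\end{proof}

\section{Appendix}

\subsection{Main ideas, difficulties, and their sources}

Aging first appears as an obstacle, since the particle system has no equilibrium of finite density. It is also the reason why the shape can be identified. Successive useful encounters are separated by a distance $\ell(t)$ that tends to infinity, so the lattice disappears in the limit.

A similar mechanism makes the chemical distance of random interlacements isotropic at low intensity. For $d\geq5$ this was proved by Hern\'andez-Torres, Li, Procaccia and Shiraishi \cite{HLPS}, following \cite{HPR}. That problem is static, whereas here a trail can only be used forwards in time. Our description of visitors through the equilibrium measure is the one that underlies Sznitman's construction of interlacements \cite{Sznitman}. Energy bounds for ranges of walks are used in that setting in \cite{RS}. The link between the capacity and the number of intersecting translates is studied in \cite{AOSS}. The counting of legs in Subsection~\ref{ss_continuum} adapts a block argument from first passage percolation \cite{Kesten}.

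The main difficulty lies in the lower bound. A particle that is active now has a substantial chance of having been active recently, so consecutive time intervals are far from independent. As in \cite{KS08}, the environment seen from the front is biased, and no subadditive ergodic theorem applies directly. Lemma~\ref{lem_split} restores exact independence at the price of a summable loss of intensity, a device known in percolation as sprinkling. The resulting concentration then upgrades a fast path of small but fixed probability to a sharp bound on the speed.

\subsection{Questions left open}

For $d\leq3$, the constant $v$ is characterized by \eqref{eq_v_low}, but we have no closed formula for it. We have treated only reaction on contact, with the same clock for both species. According to \cite{FSSS11}, a finite reaction rate should lead to the same final behaviour in dimension one. Our proofs do not cover that case, nor a reaction that resets the age of the particles.

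\end{document}
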